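\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\bC}{\mathbb C}\newcommand{\bP}{\mathbb P}\newcommand{\bZ}{\mathbb Z}
\newcommand{\bA}{\mathbb A}\newcommand{\bQ}{\mathbb Q}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}\newcommand{\cT}{\mathcal T}\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
\newcommand{\fS}{\mathfrak S}\newcommand{\fM}{\mathfrak M}\newcommand{\sx}{\mathsf x}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Pic}{Pic}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
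\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Curve Counting and Instanton Counting for All Simple Gauge Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Nekrasov's geometric engineering conjecture for pure five-dimensional gauge theory with any simple gauge group $G$: the Gromov--Witten partition function of a Calabi--Yau threefold fibred over $\bP^1$ in ALE spaces equals the instanton partition function of $G$. This includes the types $B$, $C$, $F$, $G$, where the fibration has monodromy, and both theta angles in type $C$. Refined stable pair invariants give the partition function with two independent equivariant parameters.
\end{abstract}
\maketitle

\section{Introduction}

Geometric engineering \cite{KKV} attaches a local Calabi--Yau threefold to a gauge theory, and predicts that the curves in the threefold and the instantons of the gauge theory have the same generating series. Let $G$ be a simple, simply connected complex group of rank $r$ with dual Coxeter number $h^\vee$. Let $M_n$ be the moduli space of $G$-bundles on $\bP^2$ with $c_2=n$, trivialized on the line at infinity. Nekrasov's partition function \cite{Nek,NY,KMST} has the coefficients
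\begin{equation}\label{eq:Z}
Z^\theta_n(z;q_1,q_2)=\ch H^0(M_n,\cL^{\theta}).
\end{equation}
Here $z$ lies in a maximal torus of $G$, and $q_1,q_2$ are the weights of the coordinates $x,y$ on $\bC^2$. The discrete theta angle $\theta$ is $0$, except that $\theta=1$ is also allowed in type $C_r$, $r\ge2$. In that type $\cL$ is the unique nontrivial line bundle on $M_n$ for $n>0$, linearized so that $\cL^2\cong\cO$ equivariantly.

Nekrasov conjectured that for $q_1q_2=1$ these are the coefficients of a Gromov--Witten partition function. Following Iqbal and Kashani-Poor \cite{IK1,IK2}, Zhou \cite{Zho} proved this for $SU(2)$ and supplied the combinatorics for $SU(N)$; see also \cite{EK}. The mathematical theory of the topological vertex \cite{LLLZ,MOOP} completes the $SU(N)$ case, and refined versions are in \cite{IKV,NO,HS}. These results use that the threefold is toric, which fails outside type $A$. The extension to other groups is raised as an open direction in \cite{HS}. For non-simply-laced groups there is a further difficulty: the fibration has monodromy, so it is not a bundle of ALE spaces.

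In this paper we treat all groups at once. For each $(G,\theta)$ we construct a smooth quasi-projective Calabi--Yau threefold $p\colon X\to\bP^1$. Its general fibre is the minimal resolution of a Kleinian singularity. If $G$ is simply laced, the singularity has the type of $G$, and $X$ is the fibrewise resolution of $(\cO(-1)\oplus\cO(-1))/\Gamma$, where $\Gamma\subset SL_2$ is the corresponding finite group. If $G$ has type $B_r$, $C_r$, $F_4$, $G_2$, the singularity has type $D_{r+1}$, $A_{2r-1}$, $E_6$, $D_4$, and the monodromy around two special fibres is the diagram automorphism. All compact curves lie in $r$ compact divisors $D_1,\dots,D_r$.

For a curve class $\beta$, let $n(\beta)$ be its degree over $\bP^1$, and define a weight $\lambda(\beta)$ of $G$ by $(\lambda(\beta),\alpha_i^\vee)=-D_i\cdot\beta$. Let $Z^{GW}$ be the disconnected Gromov--Witten series of $X$ without constant components, in which genus $g$ and class $\beta$ have weight $\hbar^{2g-2}\Lambda^{n(\beta)}z^{\lambda(\beta)}$. We prove in Theorem \ref{thm:main} that
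\begin{equation}\label{eq:GW}
\frac{Z^{GW}}{Z^{GW}|_{\Lambda=0}}=\sum_{n\ge0}\big((-1)^\theta\Lambda\big)^nZ_n^\theta\big(z;e^{\sqrt{-1}\hbar},e^{-\sqrt{-1}\hbar}\big).
\end{equation}
This is the case $t=1$ of an identity for the refined stable pair series:
\begin{equation}\label{eq:PT}
\frac{Z^{PT}}{Z^{PT}|_{\Lambda=0}}=\sum_{n\ge0}\big((-1)^\theta t^{h^\vee}\Lambda\big)^nZ_n^\theta(z;tq,t/q).
\end{equation}
The refinement is defined by vanishing cycles, with an orientation specified in Section \ref{sec:curves}. We do not consider matter, or the Chern--Simons levels of $SU(N)$, which the toric methods cover.

We show that both sides are given by the monopole formula. For $\theta=0$ this expression for \eqref{eq:Z} was proposed in \cite{CFHM}, and it was proved in type $A$ in \cite{NT}. Our proof of it uses the codimension two method of \cite{BFN}, the rank two calculations of \cite{BDF,NW}, and Teleman's idea of gluing two copies of a Coulomb branch \cite{Tel}.

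On the curve side, the link between twisted maps from $\bP^1$ and the monopole formula is due to Nakajima \cite{Nak}; see \cite{BT} for recent work. Placing a different $\bP^1$ at each vertex was suggested by Nakajima and Weekes \cite{NW}, following \cite{GLS}. We also use the pairs of Bryan and Steinberg \cite{BS}, whose relation to quasimaps in type $A$ is in \cite{Liu}, and wall-crossing of rational functions in the spirit of \cite{BCR}. The step that joins the two sides is a difference equation for a wall-crossing operator. It has the shape of the fermionic recursion in \cite{BF}.

The paper is arranged as follows. Section \ref{sec:mono} contains two algebraic descriptions of the monopole formula. Section \ref{sec:inst} identifies it with \eqref{eq:Z}. We construct $X$ in Section \ref{sec:X} and count its curves in Section \ref{sec:curves}. The conjecture is deduced in Section \ref{sec:Nek}.

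\section{Preliminary Results on the Monopole Formula}\label{sec:mono}

\subsection{Definitions}
Let $I=\{0,\dots,r\}$ index the simple roots $\alpha_i$ of the untwisted affine root system of $G$, long roots having square length $2$. Write
\[
\alpha_i^\vee=d_i\alpha_i,\qquad d=\max d_i,\qquad \delta=\sum a_i\alpha_i=\sum a_i^\vee\alpha_i^\vee,\qquad h^\vee=\sum a_i^\vee.
\]
We add a vertex $\infty$, joined to $0$ by a simple edge, with $d_\infty=1$. In type $C_r$ let $\alpha_r$ be the long simple root of $G$ and put $\epsilon_r=\theta/2$. All other $\epsilon_i$ are $0$. A \emph{slope of colour $i$} is an element of $\epsilon_i+d_i^{-1}\bZ$.

Fix $n$, and let $K=\bigsqcup_{i\in I}K_i$ with $|K_i|=na_i^\vee$ and $\fS=\prod\operatorname{Sym}(K_i)$. Order $K\cup\{\infty\}$ so that each $K_i$ is an interval. For $k\in K_i$ write $d_k=d_i$ and $\alpha_k^\vee=\alpha_i^\vee$, and put $c_{kl}=(\alpha_k^\vee,\alpha_l^\vee)$. Sums and products over $k<l$ include the index $\infty$ unless stated otherwise. A \emph{slope vector} $\mu$ assigns a slope $\mu_k$ of colour $i$ to each $k\in K_i$, and $\mu_\infty=0$. Define
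\[
2\Delta(\mu)=-\sum_{k<l}c_{kl}|\mu_k-\mu_l|,\qquad \deg\mu=\sum_k\mu_k\alpha_k^\vee .
\]
Let $P(\mu)$ be the product of $\prod_{j=1}^m(1-t^{2j})^{-1}$ over the multiplicities $m$ of the slopes of each colour. The monopole formula is
\begin{equation}\label{eq:H}
H_n=\sum_{\mu\bmod\fS}t^{2\Delta(\mu)}z^{\deg\mu}P(\mu),\qquad z^\delta=q.
\end{equation}

\begin{lemma}\label{lm:Delta}
We have $2\Delta(\mu)\ge\max|\mu_k|$, and $2\Delta(\mu)\equiv\sum_{k\in K_0}\mu_k+\theta n \pmod 2$.
\end{lemma}

\begin{proof}
Put $u(a)=\sum_{\mu_k>a}\alpha_k^\vee$ for $a>0$ and $u(a)=\sum_{\mu_k<a}\alpha_k^\vee$ for $a<0$. Let $u_0$ be the coefficient of $\alpha_0$ in $u$. Then
\begin{equation}\label{eq:int}
2\Delta(\mu)=-\int(u,n\delta+\alpha_\infty-u)\,da=\int\big((u,u)+u_0\big)\,da,
\end{equation}
and the integrand is a positive integer when $u\ne0$. For the parity, every $c_{kl}\mu_k$ is an integer. Since $(\alpha_k^\vee,\delta)=0$ for $k\in K$,
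\begin{equation}\label{eq:lin}
\sum_{k<l}c_{kl}(\mu_k+\mu_l)=-2\sum_{k\in K}d_k\mu_k-\sum_{k\in K_0}\mu_k ,
\end{equation}
and $2\sum d_k\mu_k\equiv\theta n$.
\end{proof}

\subsection{A difference equation}\label{ss:qt}
Let $\zeta$ be a real linear form on the span of the $\alpha_i$, $i\in I$, whose values $\zeta(\alpha_i)$ are independent over $\bQ$. Let $\mathbb K$ be the field of series $\sum c_\lambda z^\lambda$, with $\lambda\in\bigoplus_I\frac12\bZ\alpha_i$ and $c_\lambda\in\bQ((t^{-1}))$, having finitely many terms in each region $\zeta(\lambda)\le\text{const}$. Convergence in $\mathbb K$ refers to the valuation $\zeta$.

The \emph{quantum torus} consists of the sums $\sum f_u\sx^u$ with $f_u\in\mathbb K$, where $u$ is a nonnegative integer combination of the $\alpha_i^\vee$, $i\in I\cup\{\infty\}$. The product is
\[
(z^\lambda\sx^u)(z^{\lambda'}\sx^{u'})=(-t)^{(u,\lambda')-(u',\lambda)}z^{\lambda+\lambda'}\sx^{u+u'}.
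\]
We discard all $\sx^u$ with $u\not\le n\delta+\alpha_\infty$. On the part not involving $\alpha_\infty$, the rule $\tau(z^\lambda\sx^u)=z^{\lambda+u}\sx^u$ defines an automorphism. For a real number $a$ put
\[
\mathbf E_a=\prod_{i}\sum_{m\ge0}\frac{t^m\,z^{ma\alpha_i^\vee}\sx^{m\alpha_i^\vee}}{(1-t^2)\cdots(1-t^{2m})},\qquad \mathbf E=\prod_{0<a\le1}\mathbf E_a .
\]
Here $i\in I$ runs over the colours for which $a$ is a slope. Products over $a$ are taken in decreasing order.

\begin{proposition}\label{prop:diff}
The series $H_n$ is a rational function. Its denominator divides a product of factors $1\pm t^kz^u$ with $u\neq0$ and a polynomial in $t$. Suppose that $g=1+\sum_{0<u\le n\delta}g_u\sx^u$ satisfies $g=\tau(g)\mathbf E$. Then the coefficient of $\sx^{n\delta+\alpha_\infty}$ in $g\,\sx^{\alpha_\infty}g^{-1}$ is the expansion in $\mathbb K$ of $(-1)^{\theta n}t^{nh^\vee}H_n|_{q\to-q}$.
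\end{proposition}

\begin{proof}
The equation expresses $(1-z^u)g_u$ through the $g_{u'}$ with $u'<u$. So it has a unique solution, in rational functions and in any field of series containing them, and the denominators have the stated form.

The products $A_+=\prod_{a>0}\mathbf E_a$ and $A_-=\prod_{a\le0}\mathbf E_a$ are power series in $z$ and in $z^{-1}$ respectively. They satisfy $A_+=\tau(A_+)\mathbf E$ and $\tau(A_-)=\mathbf EA_-$. Thus $A_+$ and $A_-^{-1}$ both solve the equation, and as rational functions
\[
g\,\sx^{\alpha_\infty}g^{-1}=A_+\sx^{\alpha_\infty}A_- .
\]
On multiplying out, the coefficient of $\sx^{n\delta+\alpha_\infty}$ on the right becomes
\[
t^{nh^\vee}\sum_{\mu\bmod\fS}(-t)^{2\Delta(\mu)}z^{\deg\mu}P(\mu).
\]
This is a finite sum of products of a rescaled coefficient of $A_+$ and a rescaled coefficient of $A_-$. By \eqref{eq:int}, each factor converges absolutely for $|t|<1$ and $|z^{\alpha_i}|=1$. So the sum equals the rational function. Lemma \ref{lm:Delta} gives the sign.
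\end{proof}

\subsection{A space of functions}\label{ss:A}
Let $w_k,\eta_k$ ($k\in K$) be indeterminates permuted by $\fS$, and let $w_\infty=0$. Give $w_k$ the weight $t^2$. Give $\eta_k$ the weight $t^2z^{\alpha_i}$ if $k\in K_i$ with $i\ne0$, and $t^3z^{\alpha_0}$ if $k\in K_0$. For $\theta=0$ put $\Xi=1$. For $\theta=1$ adjoin the square root
\[
\Xi=\prod_{k\in K_r}\eta_k^{1/2}\prod_{k<l\text{ in }K_r}(w_k-w_l),
\]
and declare it $\fS$-invariant. The monomials
\[
Y_\mu=\prod_k\eta_k^{d_k\mu_k}\prod_{k<l}(w_k-w_l)^{c_{kl}\min(\mu_k,\mu_l)}
\]
form a basis of $\Xi\cdot\bC(w)[\eta^{\pm1}]$ over $\bC(w)$, permuted by $\fS$. By \eqref{eq:lin}, $Y_\mu$ has weight $t^{2\Delta(\mu)}z^{\deg\mu}$.

Let $H$ be a prime divisor in $\operatorname{Spec}\bC[w]$, with local ring $\cO_H$. If $H=\{w_k=w_l\}$ with $k,l$ of the same colour, put $y_k=(w_k-w_l)\eta_k$, $y_l=(w_l-w_k)\eta_l$ and
\begin{equation}\label{eq:same}
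\mathsf A_H=\Xi\cdot\cO_H\big[\eta_j^{\pm1}\ (j\ne k,l),\ y_k^{\pm1},\ y_l^{\pm1},\ \eta_k+\eta_l\big].
\end{equation}
For every other $H$ put $\mathsf A_H=\bigoplus_\mu\cO_HY_\mu$. Define $\mathsf A^\theta=(\bigcap_H\mathsf A_H)^{\fS}$.

\begin{proposition}\label{prop:A}
The character of $\mathsf A^\theta$ is $H_n$.
\end{proposition}

\begin{proof}
Filter elements $f=\sum f_\mu Y_\mu$ by the maximum of $\|\mu\|^2=\sum\mu_k^2$ over their support. It suffices to show that the possible leading coefficients at $\mu$ form exactly $\bC[w]^{\fS_\mu}$, whose character is $P(\mu)$.

Let $f\in\mathsf A^\theta$, and let $\mu$ have maximal norm in its support. Clearly $f_\mu$ is $\fS_\mu$-invariant, and it can have poles only along the divisors in \eqref{eq:same}. Fix one of these, and put $m=d_k|\mu_k-\mu_l|$. Collect the terms of $f$ that have the same $\mu_k+\mu_l$ and the same remaining slopes as $\mu$. Up to a monomial in $\Xi$, the $y$'s and the other $\eta$'s, they form a polynomial $\phi(Y)$ of degree at most $m$ in $Y=(y_k/y_l)^{\pm1}$. Its coefficient of $Y^m$ is a unit times $f_\mu(w_k-w_l)^{-m}$. By \eqref{eq:same},
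\[
\phi\in\cO_H\big[Y^{\pm1},(Y-1)/(w_k-w_l)\big].
\]
By the Leibniz rule, every element $\phi$ of this ring satisfies $(w_k-w_l)^j\phi^{(j)}(1)\in\cO_H$ for all $j$. Taking $j=m$ gives $f_\mu\in\cO_H$.

Conversely, fix $\mu$. Consider families $J=(J_{i,a})$ of subsets $J_{i,a}\subset K_i$, indexed by $i\in I$ and the slopes $a$ of colour $i$, with $|J_{i,a}|=|\{k\in K_i:\mu_k\ge a\}|$. For $k\in K_i$ let $e_k$ be the indicator function of the union of the intervals $(a-1/d_i,a]$ with $k\in J_{i,a}$. Let $e_\infty$ be that of $(-\infty,0]$, and write $\langle e\rangle=\int(e-e_\infty)$. Put
\[
f=\sum_JY_J\prod_{i,a}\psi_{i,a}(w_k:k\in J_{i,a}),\qquad
Y_J=\prod_k\eta_k^{d_k\langle e_k\rangle}\prod_{k<l}(w_k-w_l)^{c_{kl}\langle e_ke_l\rangle},
\]
where the $\psi_{i,a}$ are symmetric polynomials, almost all equal to $1$. Then $f$ is $\fS$-invariant. For different colours we have $c_{kl}\le0$ and $\langle e_ke_l\rangle\le\min(\langle e_k\rangle,\langle e_l\rangle)$. So each $Y_J$ lies in $\mathsf A_H$ for all $H$ not of the form \eqref{eq:same}.

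Now let $H=\{w_k=w_l\}$ with $k,l\in K_i$, and fix the subsets of the other colours. The sum over the subsets of colour $i$ is $\Xi$, times a unit of the ring in \eqref{eq:same}, times a finite product over $a$ of expressions
\[
\sum_{J_{i,a}}\psi_{i,a}\prod_{j\in J_{i,a}}\eta_jh_a(w_j)\prod_{j<j'\text{ in }J_{i,a}}(w_j-w_{j'})^2 .
\]
Here $h_a(w_j)$ is a Laurent monomial in the differences of $w_j$ with variables of other colours. The terms containing both or neither of $k,l$ lie in that ring. The others pair up into monomials in the remaining $\eta$'s times $b\eta_k+b'\eta_l$, where $b,b'\in\cO_H$ agree on $H$. These lie in the ring too. Hence $f\in\mathsf A^\theta$.

If the subsets of each colour are nested, then $Y_J=Y_{\mu'}$ with $\mu'\in\fS\mu$. Otherwise $(\langle e_k\rangle)_k$ has smaller norm than $\mu$, because $|J_{i,a}\cap J_{i,a'}|\le\min(|J_{i,a}|,|J_{i,a'}|)$ with strict inequality for some pair. So $f_\mu=\prod\psi_{i,a}(w_k:k\in K_i,\ \mu_k\ge a)$, and such products span $\bC[w]^{\fS_\mu}$.
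\end{proof}

\section{Results on Instanton Counting}\label{sec:inst}

Throughout, $n>0$, $q_1=tq$ and $q_2=t/q$. The variety $M=M_n$ is smooth and irreducible, of dimension $2nh^\vee$ \cite{BFG}.

\subsection{Some previous results}
Kashiwara's flag scheme $\mathcal B$ classifies $G$-bundles on the projective $x$-line with a trivialization on the formal neighbourhood of $\infty$ and a flag at $0$. Let $\pi_i$ and $\pi_i'$ be the Pl\"ucker coordinates of the highest weight vector of the $i$-th fundamental representation and of its image under the $i$-th lowering operator. The open cell is $\{\prod\pi_i\ne0\}$, and $\pi_0$ vanishes exactly on the nontrivial bundles.

Let $\mathcal Z^\alpha$ be the smooth scheme of based maps $\phi$ of degree $\alpha=\sum b_i\alpha_i^\vee$ from the projective $w$-line to $\mathcal B$. Write $\phi^*(\pi'_i/\pi_i)=R_i/Q_i$, where $Q_i$ is the monic polynomial of degree $b_i$ cutting out the zeros of $\phi^*\pi_i$. Let $w_k$ be the roots of the $Q_i$, and let $\eta_k$ be the residue of $R_i/Q_i$ at a simple root $w_k$. We use three facts.

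\smallskip
(Z1) $\mathcal Z^{n\delta}$ classifies the $G$-bundles on $\bP^1\times\bP^1$ with $c_2=n$ that are trivialized on $\{x=\infty\}\cup\{w=\infty\}$ and trivial on $\{x=0\}$. This is the description by parabolic bundles in \cite[\S9]{BFG}: in degree $n\delta$ the Borel reduction along $x=0$ has degree zero, so it is constant.

(Z2) Over pairs of disjoint configurations of roots, $\mathcal Z^{\alpha+\alpha'}$ is \'etale locally $\mathcal Z^\alpha\times\mathcal Z^{\alpha'}$ \cite[\S2]{BFG}. The isomorphism changes $\phi$ near each root by a regular unipotent gauge transformation. So it preserves the polar parts of the $R_i/Q_i$, and hence the $w_k$ and $\eta_k$; compare \cite[\S3]{BDF}.

(Z3) $\mathcal Z^{b\alpha_i^\vee}$ is the space of coprime pairs $(Q_i,R_i)$ with $\deg R_i<b$. For two different colours, $\mathcal Z^{\alpha_1^\vee+\alpha_2^\vee}$ is the smooth locus of the spectrum of
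\[
\bigoplus_{\mu_k\in d_k^{-1}\bZ}\bC[w_1,w_2]\,\eta_1^{d_1\mu_1}\eta_2^{d_2\mu_2}(w_1-w_2)^{(\alpha_1^\vee,\alpha_2^\vee)\min(\mu_1,\mu_2)}.
\]
Indeed such maps land in the flag variety of a Levi subgroup of rank two. These cases are computed in \cite[\S5]{BDF} and \cite[\S3(i), Appendix A]{NW}, and for affine $SL_2$ in \cite[\S2.8]{FR}.

\subsection{A pencil of conics}
Let $N_x,N_y\subset M$ be the loci of bundles that are nontrivial on the lines $x=0$ and $y=0$. They are the zero loci of determinants of cohomology. A component of $N_x$ is invariant under translation in $y$. If it lay in $N_y$, its bundles would be nontrivial on all lines $y=c$. This is impossible, since these lines specialize to the line at infinity. So $N_x$ and $N_y$ are divisors with no common component.

Put $w=xy$, and let $\Sigma$ be the blowup of $\bP^1_x\times\bP^1_w$ at the origin. The complement in $\Sigma$ of $\{x=\infty\}$, $\{w=\infty\}$ and the proper transform of $\{x=0\}$ is $\bC^2_{x,y}$. The surfaces $\Sigma$ and $\bP^2$ are related by blowups of points outside $\bC^2$, and a bundle trivial on a $(-1)$-curve descends to the blowdown. So $M$ also classifies bundles on $\Sigma$ trivialized on these three curves. The exceptional curve of $\Sigma$ is the line $x=0$ of $\bP^2$. By (Z1),
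\[
U:=M\setminus N_x\cong\mathcal Z^{n\delta}.
\]

The same description extends the universal map $\phi$ to $M\times(\bP^1\setminus0)$. The closure in $M\times\bP^1$ of the divisor of $\phi^*\pi_i$ misses $M\times\infty$, so it is finite and flat over $M$. Thus $Q_i$ extends to $M$, and $R_i$ is regular for $w\ne0$. For a suitable choice of Borel subgroup, $\pi_i'/\pi_i$ has weight $z^{\alpha_i}$ for $i\ne0$. The function $\pi'_0/\pi_0$ is a coefficient of $x^{-1}$ in a loop, and has weight $tz^{\alpha_0}$. So $w_k$ and $\eta_k$ have the weights of \S\ref{ss:A}.

Let $U'\subset U$ be the open set where each multiple root of $\prod Q_i$ either involves only one colour or is a double root. By (Z2) and (Z3), the map $(Q_i)$ on $U'$ is equidimensional, and its image meets every divisor.

\begin{lemma}\label{lm:codim}
\textup{(a)} A unit on $U'$ that is invariant under the subtorus $t=1$ is constant.

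\textup{(b)} $U\setminus U'$ has codimension at least two.
\end{lemma}

\begin{proof}
(a) Over distinct roots a unit has the form $h(w)\prod\eta_k^{m_k}$. By $\fS$-invariance $m_k$ depends only on the colour, and then torus invariance gives $m_k=0$. The function $h$ has no zeros or poles, so it is constant.

(b) Serre duality on the tangent spaces $H^1(\bP^2,\operatorname{ad}(-1))\cong H^1(\bP^2,\operatorname{ad}(-2))$ gives a nowhere vanishing volume form on $M$, invariant under the subtorus $t=1$. By (Z3), the form $\Omega=\bigwedge_k(dw_k\wedge d\log\eta_k)$ has no zeros or poles on $U'$. By (a), it is a constant multiple of the volume form.

Suppose that a prime divisor lies in $U\setminus U'$. Along it a cluster of at least three roots collides, and at least two colours occur in the cluster. Pass to the strict henselization of its local ring, and extend its valuation $v$ to the roots. The mean $\bar w$ of the cluster is regular. For each colour in the cluster, the product of the corresponding $w_k-\bar w$ lies in the maximal ideal. So $\sum v(w_k-\bar w)\ge2$, and after omitting the smallest term the sum is at least $4/3$.

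Use as coordinates $\bar w$, the $w_k-\bar w$ that were not omitted, and the roots outside the cluster. Then $\Omega$ is a wedge product of logarithmic differentials times a function of valuation at least $4/3$. Such a wedge product has at most a logarithmic pole. So $\Omega$ vanishes along the divisor, a contradiction.
\end{proof}

Over $U$, the divisor $\{Q_0(0)=0\}$ is therefore irreducible and reduced. For a chosen $k_0\in K_0$ its valuation is $v_0(\sum f_m\eta^m)=\min_m\operatorname{ord}_{w_{k_0}}f_m$.

\begin{lemma}\label{lm:Nx}
The divisor $N_x$ is irreducible, and its valuation is
\[
v\Big(\sum f_m\eta^m\Big)=\min_m\big(\operatorname{ord}_{w_{k_0}}f_m+m_{k_0}\big).
\]
\end{lemma}

\begin{proof}
The conics $xy=w$ pass through two fixed points $o_1,o_2$ at infinity. A bundle is trivial on such a conic, including the nodal one, exactly when $\operatorname{ad}(-o_1)$ has no cohomology on it. So the nontrivial locus is a divisor in $M\times\bA^1$. It agrees with $\{Q_0=0\}$ for $w\neq0$ and does not contain $M\times0$, so the two sets coincide. Hence $\{Q_0(0)=0\}=N_x\cup N_y$, and $N_y$ is irreducible with valuation $v_0$.

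Let $\sigma$ be the automorphism of $M$ that exchanges $x$ with $y$ and changes the framing by a lift of the longest Weyl group element. It exchanges $N_x$ with $N_y$, and $q_1$ with $q_2$. For $w\ne0$, the point $\phi(w)$ lies in the open cell exactly when the bundle is trivial on the conic and the Borel subgroups $B_-$ at $o_1$ and $B$ at $o_2$ are opposite. This condition is $\sigma$-invariant. So $\sigma$ preserves $Q_0$ and $\prod Q_i$.

It therefore lifts to an automorphism of $\bC(w)[\eta^{\pm1}]$ that permutes the $w_k$ and fixes those of colour $0$. Such an automorphism takes monomials in $\eta$ to $\bC(w)$-multiples of monomials. Hence
\[
v\Big(\sum f_m\eta^m\Big)=\min_m\Big(\operatorname{ord}_{w_{k_0}}f_m+\sum_km_kv(\eta_k)\Big).
\]
At a general point of $N_x$ all roots are simple and only $w_{k_0}$ is zero. For $k\in K_i$ with $k\ne k_0$, the point $\phi(w_k)$ lies in the Schubert cell of the $i$-th simple reflection, where $\pi_i'\ne0$. Thus $v(\eta_k)=0$.

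Put $\kappa=v(\eta_{k_0})$, and let $F$ be the monomial $Y_{(1,\dots,1)}$ for $\theta=0$. It has weight $q_1^n$. By (Z3) and Lemma \ref{lm:codim}(b) it is a unit on $U$, so its divisor is $\kappa N_x$. Then $F\cdot\sigma^*F/Q_0(0)^\kappa$ is a unit on $M$ of weight $t^{2n(1-\kappa)}$. By Lemma \ref{lm:codim}(a), $\kappa=1$.
\end{proof}

\subsection{The monopole formula}

\begin{theorem}\label{thm:inst}
In type $C_r$, $r\geq 2$, we have $\Pic M_n=\bZ/2$. For all $(G,\theta)$ we have $H^0(M_n,\cL^\theta)\cong\mathsf A^\theta$, and hence $Z_n^\theta(z;tq,t/q)=H_n$.
\end{theorem}

\begin{proof}
A rational function on $M$ is regular if it has no poles on $U'$ or along $N_x$. By (Z2), (Z3) and Lemma \ref{lm:Nx}, these are the conditions defining $\mathsf A^0$. More precisely, if $c_{kl}<0$, two divisors lie over $\{w_k=w_l\}$; this includes the case $l=\infty$. They have monomial valuations $v_k,v_l$, where
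\[
v_k(w_k-w_l)=1,\qquad v_k(\eta_k)=|c_{kl}|/d_k,\qquad v_k(\eta_j)=0\quad(j\neq k).
\]
The space $\mathsf A_H$ is defined by $v_k,v_l\ge0$. In particular $\cO(M)=\mathsf A^0$, whose units are constant by Lemma \ref{lm:Delta} and Proposition \ref{prop:A}.

In type $C_r$ the extended diagram is the chain $\infty,0,1,\dots,r$. After removing the two divisors attached to each edge, $M$ agrees up to codimension two with an open set in the affine space of the $(Q_i,R_i)$. So these divisors generate $\Pic M$. The functions $Q_0(0)$ and $\Res(Q_{i-1},Q_i)$ reduce the generators to one class $N_i$ for each edge, $0\le i\le r$. The functions $\Res(Q_i,R_i)$ give the relations
\[
N_0=\pm2N_1,\qquad N_i=\pm N_{i+1}\quad(0<i<r),\qquad 2N_r=0.
\]
The last relation is the divisor of $\Res(Q_r,R_r)=\pm\Xi^2$, with $\Xi$ as defined for $\theta=1$. This function is not a square, so $N_r\neq0$ and $\cL=\cO(N_r)$. Multiplication by $\Xi$ identifies the sections of $\cL$ with the elements of $\Xi\cdot\bC(M)$ on which all divisorial valuations of $M$ are nonnegative. These form $\mathsf A^1$. Now apply Proposition \ref{prop:A}.
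\end{proof}

\section{Results on the Threefold $X$}\label{sec:X}

\subsection{Modules}
Let $C=\bP^1$. For $i\in I\cup\{\infty\}$, let $C_i=C$ if $d_i=1$. Otherwise let $C_i\cong\bP^1$ be the cyclic cover of degree $d$ branched over two fixed points. Let $C^\circ\subset C$ be the unbranched locus. For an edge $e$ joining $i$ and $j$, let $C_e$ be the larger of $C_i$ and $C_j$, and let $d_e$ be its degree over $C$. A multiple bond counts as one edge, except that affine $A_1$ has two edges. For each orientation $h\colon i\to j$ of $e$ put
\[
L_h=\cO_{C_e}\big(-1+d_e(\epsilon_j-\epsilon_i)\big),
\]
and fix an isomorphism $L_h\otimes L_{\bar h}\cong\omega_{C_e}$. Choose an acyclic orientation of the diagram. Give $h$ the sign $+$ if it agrees with this orientation, and $-$ otherwise.

A \emph{module} $V$ consists of coherent sheaves $V_i$ on $C_i$ and maps $B_h\colon V_i\to V_j\otimes L_h$ between their pullbacks to $C_e$, such that for each $i$
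\[
\sum_{h\colon i\to j}\pm\operatorname{tr}_{C_e/C_i}(B_{\bar h}B_h)=0\quad\text{in }\Hom(V_i,V_i\otimes\omega_{C_i}).
\]
It is \emph{unframed} if $V_\infty=0$ and \emph{framed} if $V_\infty\cong\cO_C$. It is \emph{nilpotent} if it has a finite filtration on whose quotients all $B_h$ vanish. Put
\[
\rk V=\sum(\rk V_i)\alpha_i^\vee,\qquad\deg V=\sum(\deg V_i+\epsilon_i\rk V_i)\alpha_i .
\]
The line bundle $\cO_{C_i}(m)$ has \emph{slope} $a=m/d_i+\epsilon_i$. It defines a module $S_{i,a}$ of degree $a\alpha_i^\vee$. We write $S_\infty=S_{\infty,0}$.

A component of $B_h$ from slope $a$ to slope $a'$ is a section of $\cO(d_e(a'-a)-1)$. So \emph{the maps $B_h$ strictly increase slopes}. If $V$ is locally free, the summands of slope $>a$ therefore form a submodule $V^{>a}$, and $V$ is nilpotent.

Let $\cA$ be the derived category of collections $(V_i,B_h)$ in which $h$ runs over the positive arrows only, with no relation. It is glued from the categories $D^b(C_i)$, so it is smooth and proper, and its heart has homological dimension at most two. Let $\cD$ be the category of finite dimensional dg modules over its $3$-Calabi--Yau completion \cite{Kel}. Its objects are pairs $(V,\psi\colon\Theta V\to V)$, where $V\in\cA$ and $\Theta$ is the inverse Serre functor shifted by $2$. There is a triangle
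\begin{equation}\label{eq:tri}
\RHom_\cD(V,V')\to\RHom_\cA(V,V')\to\RHom_\cA(V',V)^\vee[-2].
\end{equation}

The functor $\Theta$ is right exact, so $\cD$ inherits a $t$-structure. For $V$ in the heart, $\psi$ is an element of $\Ext^2_\cA(V,V)^\vee$. By Serre duality on the curves, this is a choice of the negative arrows satisfying the relation above. So the heart of $\cD$ is the category of modules, and $\RHom_\cD(V,V')$ is the total complex of
\begin{equation}\label{eq:three}
\bigoplus_i\RHom(V_i,V_i')\to\bigoplus_{h\colon i\to j}\RHom_{C_e}(V_i,V'_j\otimes L_h)\to\bigoplus_i\RHom(V_i,V'_i\otimes\omega_{C_i}),
\end{equation}
with the usual differentials of a preprojective algebra. Evaluating on the $S_{i,a}$ gives
\begin{equation}\label{eq:Euler}
\chi(V,V')=(\rk V,\deg V')-(\rk V',\deg V).
\end{equation}

\subsection{Definition of $X$}
Consider the unframed torsion modules of degree $\delta$ that are generated by $V_0$. The sheaf $V_0$ has length one, and the module is scheme-theoretically supported over a point of $C$. These modules have a fine moduli scheme, locally closed in a Grassmann bundle over $C$. By \cite{King}, over an affine open set of $C$ it is projective over the affine variety of semisimple modules.

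\'Etale locally over $C^\circ$, an unframed module is a family of modules over the preprojective algebra of the unfolded diagram, in which each vertex $i$ is replaced by $d_i$ copies. This is the affine diagram of the singularity named in the introduction. Let $X^\circ$ be the part of the moduli scheme over $C^\circ$ where the unfolded dimension vector is the minimal imaginary root. By the McKay correspondence \cite{KV}, $X^\circ\to C^\circ$ is an \'etale locally trivial family of minimal resolutions, whose monodromy permutes the $d_i$ copies.

We define $X$ to be the reduced closure of $X^\circ$, with its projection $p\colon X\to C$. Let $E_\mathfrak p$ be the module at a point $\mathfrak p\in X$. Let $\cE$ be the universal module. Its components give vector bundles $\cE_i$ of rank $a_i$ on $X$, generated by sections locally over $C$, and we normalize $\cE_0=p^*\cO(1)$. The nilpotent locus $D\subset X$ is closed in a relative Quot scheme, so it is projective.

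For a complex $F$ on $X$ with compact support, and for $V\in\cD$, put
\[
\Phi(F)=R\Gamma(X,\cE\otimes F)\in\cD,\qquad\Psi(V)=\RHom_\cD(V,\cE)^\vee .
\]
Then $\Hom(V,\Phi F)=\Hom(\Psi V,F)$, and \eqref{eq:three} gives
\begin{equation}\label{eq:O}
\RHom(S_\infty,\Phi F)=R\Gamma(X,F)[-1].
\end{equation}

\begin{theorem}\label{thm:X}
\textup{(a)} $X$ is a smooth threefold with trivial canonical bundle, and $\Phi$ is fully faithful.

\textup{(b)} $\Phi$ identifies $D^b_D(X)$ with the category of complexes whose cohomology modules are unframed and nilpotent.

\textup{(c)} $D$ contains all compact curves of $X$, and its fibres over $C$ have dimension one. It is the union of irreducible divisors $D_1,\dots,D_r$, where $D_i$ is the closure of the exceptional curves of type $i$ in $X^\circ$.

\textup{(d)} If $F$ is a sheaf of dimension at most one on $X$, with compact support and curve class $\beta$, then $\rk\Phi F=n(\beta)\delta$ and $\deg\Phi F=\chi(F)\delta+\lambda(\beta)$.
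\end{theorem}

\begin{proof}
(a) We follow \cite{BKR}. Let $\cK$ be the perfect complex on $X\times X$ with fibres $\RHom(E_\mathfrak p,E_{\mathfrak p'})$. Off the diagonal, $\Hom$ and $\Ext^3$ vanish, and $\chi=0$. So there $\cK$ is locally a map between two vector bundles of equal rank, and its support is empty or has dimension at least $5$.

That support lies in $X\times_CX$. It does not meet the part over $C^\circ$. There \eqref{eq:three} consists of two copies of the complex computing $\Ext^*$ over the preprojective algebra, which is acyclic for distinct points of the minimal resolution. What remains has dimension $4$. So $\cK$ is supported on the diagonal.

The complex $\Psi(E_\mathfrak p)$ is thus supported at $\mathfrak p$, with amplitude $[-3,0]$. Its $H^0$ is the structure sheaf of the largest subscheme on which $\cE$ is locally the constant family $E_\mathfrak p$. This is $\cO_\mathfrak p$, because $X$ lies in a fine moduli scheme. On an irreducible threefold, the intersection theorem \cite[\S5]{BKR} says that these properties force $\mathfrak p$ to be a smooth point and $\Psi(E_\mathfrak p)=\cO_\mathfrak p$.

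So $\cK^\vee$ is a line bundle on the diagonal, and the identity of $\cE$ trivializes it. Calabi--Yau duality identifies $\cK^\vee$ with the transpose of $\cK[3]$, which is $\omega_X^{-1}$ on the diagonal. Hence $\omega_X\cong\cO_X$. Since $\cK^\vee$ is the kernel of $\Psi\Phi$, the functor $\Phi$ is fully faithful.

(b) For a torsion module $E$, the complex $\RHom(S_{i,a},E)$ has three terms. It is exact at both ends unless $E$ has a submodule or quotient of length one at the vertex $i$. Suppose that $E$ is unframed and simple of length greater than one. Then $(\alpha_i^\vee,\deg E)=\chi(S_{i,a},E)\le0$ for all $i\in I$, which forces $\deg E\in\bZ\delta$. Consequently each $E_\mathfrak p$ is simple or nilpotent, and in the first case $\RHom(S_{i,a},E_\mathfrak p)=0$.

So for $S=S_{i,a}$ with $i\in I$, the complex $\Psi S$ is supported on $D$. It is nonzero, as one sees on $X^\circ$. The cone of $S\to\Phi\Psi S$ is left orthogonal to the image of $\Phi$, and by duality also right orthogonal. Thus $\Phi\Psi S$ is a direct summand of the indecomposable object $S$, so it equals $S$. The objects $S$ generate the category in question, and $\Phi$ clearly maps $D_D^b(X)$ into it.

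(c) For $i\ne0$, the three-term complex $\RHom(S_{i,a},\cE)$ is exact at the right end. So $\Psi S_{i,a}$ is the cokernel of an injection between vector bundles of equal rank. Let $D_i$ be the divisor of its determinant. On $X^\circ$ it is the reduced union of the exceptional curves of type $i$ \cite{KV}. A nilpotent $E_\mathfrak p$ has a submodule of length one at some $i\ne0$, so $D=\bigcup D_i$.

Locally over $C$, the map from $X$ to its image in the variety of semisimple modules is projective and birational. It is injective outside $D$, and it contracts each connected component of a fibre of $D\to C$. Suppose a fibre of $p$ contained a component $D'$ of $D$. By the negativity lemma, $D'\cdot\Gamma<0$ for some compact curve $\Gamma$ in a fibre. But $\Phi\cO_{D'}$ and $\Phi\cO_\Gamma$ have rank zero, so $D'\cdot\Gamma=-\chi(\cO_{D'},\cO_\Gamma)=0$ by \eqref{eq:Euler}. This proves the assertions about the $D_i$ and the fibres.

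A compact curve in a fibre is contracted, so it lies in $D$. If $\Gamma$ is an irreducible compact curve dominating $C$, then $\Phi\cO_\Gamma$ is a locally free module, hence nilpotent. Its quotients $E_\mathfrak p$, for $\mathfrak p\in\Gamma$, are nilpotent too.

(d) The rank is clear. By \eqref{eq:O}, the coefficient of $\alpha_0$ in $\deg\Phi F$ is $\chi(F)$. For $i\neq0$, \eqref{eq:Euler} and Riemann--Roch give $(\alpha_i^\vee,\deg\Phi F)=\chi(\Psi S_{i,a},F)=-D_i\cdot\beta$.
\end{proof}

We record three consequences.

First, for a sheaf $F$ supported on $D$, the complex $\Phi F$ lies in degrees $0$ and $1$. Let $\cT$ be the class of such sheaves for which $\Phi F$ is a module. It is closed under quotients and extensions. The hypercohomology spectral sequence shows that if $F$ is a complex and $\Phi F$ is a module, then $F$ lies in degrees $-1$ and $0$, and there is an exact sequence of modules
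\begin{equation}\label{eq:tilt}
0\to\Phi(H^{-1}F[1])\to\Phi F\to\Phi(H^0F)\to0 .
\end{equation}

Second, $\cO_\Gamma\in\cT$ for every compact subscheme $\Gamma$. Indeed $R^1p_*\cO_X=0$ by Grauert--Riemenschneider vanishing, and $R^2p_*$ vanishes on all coherent sheaves. So $R^1p_*\cO_\Gamma=0$, and the $\cE_i$ are generated by sections locally over $C$.

Third, by (d), the pair $(n(\beta),\lambda(\beta))$ determines the degrees of the $\cE_i$ on $\beta$, and hence the degree of an ample bundle. So only finitely many effective classes share the same pair.

\section{Results on Curve Counting}\label{sec:curves}

From now on we identify a compactly supported sheaf $F$ with $\Phi F$. We fix $n$ and choose $\zeta$ as in \S\ref{ss:qt}, with
\begin{equation}\label{eq:zeta}
0<\zeta(\delta)\ll\zeta(\alpha_i)\qquad(i=1,\dots,r).
\end{equation}

\subsection{Refined invariants}
The derived moduli stack of objects of $\cD$ is the $(-1)$-shifted cotangent stack of that of $\cA$ \cite{BD,BCS}, and its symplectic form is additive under direct sums. Let $\fM$ be the open substack of objects without negative self-extensions. By \eqref{eq:tri}, the line bundle $\det\RHom_\cA(V,V)$ is an orientation of $\fM$. It is compatible with direct sums, because the same triangle gives
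\[
\det\RHom_\cD(V,V')=\det\RHom_\cA(V,V')\otimes\det\RHom_\cA(V',V).
\]
Let $\varphi$ be the associated monodromic mixed Hodge module \cite{BBBJ,Des}. For a constructible set $\cU\subset\fM$ that is bounded in each class, put
\[
[\cU]=\sum_{u,\lambda}\sum_{j,k}(-1)^j\dim\operatorname{gr}^W_kH^j_c(\cU_{u,\lambda},\varphi)\,t^k\,z^\lambda\sx^u,
\]
where $\cU_{u,\lambda}$ is the part of rank $u$ and degree $\lambda$. The square root of the Tate class has weight polynomial $-t$.

We use the integral identity of Kontsevich and Soibelman \cite{KS}, in the form proved in \cite[Theorem 1.2]{Des}; see also \cite{KPS}. Consider an oriented $d$-critical stack, quasi-separated with affine stabilizers. Pull $\varphi$ back to the stack of filtered points, and push it forward with compact supports to the stack of graded points. The result is the module $\varphi$ of the latter stack, twisted by the square root of the Tate class to the power of the virtual dimension of the positive weight directions. For triangles $E_1\to E\to E_2$ this power is $-\chi(E_2,E_1)=\chi(E_1,E_2)$.

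\begin{lemma}\label{lm:Hall}
Let $\cU_1,\cU_2$ be constructible sets as above, with no negative extensions between their objects and with $\Hom(\cU_1,\cU_2)=0$. Let $\cU$ be the set of $E$ that fit in a triangle $E_1\to E\to E_2$ with $E_j\in\cU_j$. Then $[\cU]=[\cU_1][\cU_2]$, provided $[\cU_1]$ and $[\cU_2]$ converge.
\end{lemma}

\begin{proof}
The vanishing makes the triangle unique. So the stack of triangles maps to $\cU$ bijectively on points and on automorphism groups. Apply the integral identity, the Thom--Sebastiani theorem and \eqref{eq:Euler}.
\end{proof}

By \eqref{eq:O}, a sheaf $F$ of dimension at most one with a section $s$ defines a triangle $F\to E\to S_\infty$. We call $E=(F,s)$ a \emph{pair}. By duality,
\begin{equation}\label{eq:dual}
\Ext^k(F,S_\infty)=H^{2-k}(X,F)^\vee .
\end{equation}
This vanishes for $k\le0$. So $E$ lies in $\fM$, and it determines $(F,s)$ up to isomorphism. Recall that $(F,s)$ is a \emph{stable pair} if $F$ is pure of dimension one or zero as a sheaf, and $\coker s$ has finite length \cite{PT}. Their moduli schemes $P_\chi(X,\beta)$ are projective, by Theorem \ref{thm:X}(c).

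\begin{lemma}\label{lm:open}
The map $P_\chi(X,\beta)\times B\mathbb G_m\to\fM$ is an open immersion.
\end{lemma}

\begin{proof}
The source is open in the truncation of the derived stack of triangles $F\to E\to S_\infty$, because $\Phi$ is fully faithful and $S_\infty$ is rigid. The map is injective on points and bijective on automorphisms. The cone of the map of tangent complexes is $\RHom(F,S_\infty)[1]$, which lies in degrees $\ge0$. So the map is \'etale on truncations if $\Ext^1(F,S_\infty)$ injects into the obstruction space.

It suffices that composition with $s$ embeds this group in $\Ext^2(F,F)$. By \eqref{eq:O} and duality, this is the map $\Ext^2_X(F,\cO_X)\to\Ext^2_X(F,F)$. Its source is $H^0$ of the pure sheaf $\mathcal Ext^2(F,\cO_X)$. At a generic point of the support, $F$ is a quotient of $\cO_X$, and $\mathcal Ext^2(F,\cO_X)\to\mathcal Ext^2(F,F)$ is an isomorphism. So the map is injective.
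\end{proof}

Thus $P_\chi(X,\beta)$ inherits an oriented $d$-critical structure. Let $PT_{\chi,\beta}(t)\in\bZ[t^{\pm1}]$ be the weight polynomial of its vanishing cycle cohomology. By \cite{Beh}, $PT_{\chi,\beta}(1)$ is the usual stable pair invariant. Define
\[
Z^{PT}=\sum_n\Lambda^nPT_n=\sum_{\chi,\beta}PT_{\chi,\beta}(t)\,(-q)^\chi\,\Lambda^{n(\beta)}z^{\lambda(\beta)} .
\]
The stable pairs of degree $n$ over $C$ then have class $\frac{t}{1-t^2}\,PT_n|_{q\to-q}\,\sx^{n\delta+\alpha_\infty}$. The first factor comes from $B\mathbb G_m$.

\subsection{Generically stable modules}
A framed locally free module $E$ is \emph{generically stable} if $\zeta(\rk V)>0$ for all its unframed submodules $V$ of positive rank, and $\zeta(\rk V)<0$ for all its unframed quotients $V$ of positive rank. By Galois descent of the Harder--Narasimhan filtration, this is King stability of the geometric generic fibre of $E$, where each copy of the vertex $i$ has parameter $\zeta(\alpha_i)$. In particular it is a constructible condition.

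Let $\epsilon>0$ be the minimum of $|\zeta(u)|$ over the ranks $0<u\le n\delta$. If a locally free module $V$ is framed or unframed, then
\[
\zeta(\deg V)=\int_0^\infty\zeta(\rk V^{>a})\,da-\int_{-\infty}^0\zeta(\rk V/V^{>a})\,da ,
\]
and the modules under the integrals are unframed. Call $V$ \emph{positive} if $\zeta(\rk V^{>a})\ge0$ for all $a>0$ and $\zeta(\rk V/V^{>a})\le0$ for all $a<0$. A positive module of rank at most $n\delta+\alpha_\infty$ satisfies
\begin{equation}\label{eq:bound}
\zeta(\deg V)\ge\epsilon\max|\text{slope of }V| .
\end{equation}
So the positive modules with $\zeta(\deg V)$ bounded above form a bounded family. Generically stable modules are positive. Those of rank $n\delta+\alpha_\infty$ therefore have a class
\[
\tfrac{t}{1-t^2}\,B_n\,\sx^{n\delta+\alpha_\infty},\qquad B_n\in\mathbb K .
\]

\begin{proposition}\label{prop:BS}
We have $B_n=(PT_n/PT_0)|_{q\to-q}$ in $\mathbb K$. Moreover, for effective $\beta$, the weight $\lambda(\beta)$ is a nonnegative combination of $\alpha_1,\dots,\alpha_r$.
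\end{proposition}

\begin{proof}
Let $\cV\subset\cT$ consist of the sheaves supported over finitely many points of $C$. They have dimension at most one and no $H^1$. Following \cite{BS}, call $(F,s)$ a \emph{BS pair} if $\coker s\in\cV$ and $\Hom(\cV,F)=0$. We claim that the BS pairs of degree $n$ over $C$ are exactly the generically stable modules of rank $n\delta+\alpha_\infty$.

In the chamber \eqref{eq:zeta}, the quiver variety of the unfolded diagram is the Hilbert scheme of $n$ points on the minimal resolution \cite{Kuz}. That is, the stable modules are the McKay transforms of the quotients of length $n$ of the structure sheaf, and their arrow $0\to\infty$ is zero.

Let $E$ be generically stable. Its arrow $0\to\infty$ vanishes generically, hence everywhere. So $E$ is an extension of $S_\infty$ by a locally free module $\Phi F$. In \eqref{eq:tilt} the first term has rank zero, so it vanishes. Thus $F\in\cT$. The section $s$ generates $F$ over the generic point of $C$, so $\coker s\in\cV$. Also $\Hom(\cV,F)=0$, because $\Phi F$ is torsion free.

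Conversely, let $(F,s)$ be a BS pair. The image and cokernel of $s$ lie in $\cT$, so $F\in\cT$. If $\Phi F'$ is the torsion submodule of $\Phi F$, then $H^0F'\in\cV$ and $\Hom(F',F)=\Hom(H^0F',F)=0$. So the pair is a locally free module, and its generic fibre is stable. This proves the claim.

If $\Gamma$ is an irreducible compact curve dominating $C$, then $(\cO_\Gamma,1)$ is a BS pair. So $\zeta(\chi(\cO_\Gamma)\delta+\lambda(\Gamma))\ge0$ by \eqref{eq:bound}. Letting $\zeta(\delta)\to0$, with the $\zeta(\alpha_i)>0$ arbitrary, gives $\lambda(\Gamma)\ge0$. If $\Gamma$ lies in a fibre, then $\lambda(\Gamma)=\sum_i(\deg\cE_i|_\Gamma)\alpha_i>0$. This proves the second assertion.

Let $\cW\subset\cV$ consist of the sheaves without subsheaves of finite length. They are torsion modules with $\chi\ge0$ and $\lambda\ge0$. So $[\cW]$ converges to an element $W(z)\in\mathbb K$ with constant term $1$. Let $\cU$ be the set of pairs of degree $n$ over $C$ in which $F$ has no subsheaf of finite length and $\coker s\in\cV$. We decompose $\cU$ in two ways.

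Dividing $F$ by its largest subsheaf in $\cV$ exhibits a member of $\cU$ as an extension of a BS pair by an object of $\cW$. Every such extension lies in $\cU$.

Taking the preimage in $F$ of the finite length part of $\coker s$ exhibits a member of $\cU$ as an extension of an object of $\cW$ by a stable pair. Every such extension is again a pair, since $\Ext^1(\cW,S_\infty)=0$ by \eqref{eq:dual}, and it lies in $\cU$.

The vanishing conditions of Lemma \ref{lm:Hall} follow from \eqref{eq:O}, \eqref{eq:dual} and the definitions. We obtain
\[
W\cdot\big(B_n\sx^{n\delta+\alpha_\infty}\big)=\big(PT_n|_{q\to-q}\,\sx^{n\delta+\alpha_\infty}\big)\cdot W .
\]
Since $\delta$ is orthogonal to all degrees, the ratio of $PT_n|_{q\to-q}$ to $B_n$ is a factor independent of $n$. It is found by taking $n=0$, where $B_0=1$.
\end{proof}

\subsection{The wall-crossing operator}

\begin{theorem}\label{thm:B}
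$B_n$ is the expansion in $\mathbb K$ of $(-1)^{\theta n}t^{nh^\vee}H_n|_{q\to-q}$.
\end{theorem}

\begin{proof}
\emph{Step 1: finite wall-crossing.} Let $\rho$ be the linear form with $\rho(\alpha_i)=1$ for $i\in I$. For a real linear form $\xi$ and an unframed module $V$, put
\[
\ell_\xi(V)=\rho(\deg V)-\xi(\rk V).
\]
Let $\cT_\xi$ consist of the $V$ all of whose nonzero quotients have $\ell_\xi>0$. Let $\cF_\xi$ consist of those all of whose submodules have $\ell_\xi\le0$. This is a torsion pair: the torsion part of $V$ is the smallest submodule on which $\ell_\xi$ is maximal. Torsion modules lie in $\cT_\xi$, so the objects of $\cF_\xi$ are locally free.

Call a framed module $E$ \emph{$\xi$-stable} if $\Hom(\cT_\xi,E)=0=\Hom(E,\cF_\xi)$. Let $\Pi_\xi$ be the class of the set of $\xi$-stable modules. If $\xi\le\xi'$ on all $\alpha_i$, then $\cT_{\xi'}\subset\cT_\xi$, and we put $W(\xi',\xi)=[\cT_\xi\cap\cF_{\xi'}]$. Testing the conditions on $V^{>a}$ and $V/V^{>a}$ bounds the slopes in all these sets. So they are bounded in each rank, and Quot schemes show that they are constructible. Lemma \ref{lm:Hall} gives
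\begin{equation}\label{eq:cocycle}
W(\xi'',\xi')W(\xi',\xi)=W(\xi'',\xi),\qquad W(\xi',\xi)\Pi_\xi=\Pi_{\xi'}W(\xi',\xi).
\end{equation}
For the second identity, both sides count the framed $E$ with $\Hom(\cT_{\xi'},E)=0=\Hom(E,\cF_\xi)$. On the left one splits off the largest submodule in $\cT_\xi$, and on the right the largest quotient in $\cF_{\xi'}$. Any two forms have a common lower bound. So $W(\xi',\xi)$ extends uniquely to all pairs of forms, with \eqref{eq:cocycle} remaining true.

\emph{Step 2: initial values.} The class $\cF_{c\rho}$ consists of the locally free modules with all slopes at most $c$. A locally free module lies in $\cT_{c\rho}$ exactly when all its slopes exceed $c$. In a $0$-stable module all slopes are therefore $0$, all maps $B_h$ vanish, and no unframed summand can occur. Thus $\Pi_0=\frac t{1-t^2}\sx^{\alpha_\infty}$.

The slope filtration of an unframed locally free module has quotients $\bigoplus_iS_{i,a}^{\oplus m_i}$. By \eqref{eq:three} there are no extensions between modules $S_{i,a}$ with the same $a$. The object $S_{i,a}^{\oplus m}$ therefore defines an open substack $BGL_m$, whose weight polynomial is
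\[
\frac{(-t)^{m^2}}{\prod_{j=0}^{m-1}(t^{2m}-t^{2j})}=\frac{t^m}{(1-t^2)\cdots(1-t^{2m})}.
\]
By Lemma \ref{lm:Hall}, $W(\rho,0)=\mathbf E$.

Tensoring with $\cO_C(1)$ is an autoequivalence of $\cA$, so it preserves $\varphi$. It takes $\cT_\xi$ to $\cT_{\xi+\rho}$. Hence $\tau W(\xi',\xi)=W(\xi'+\rho,\xi+\rho)$.

\emph{Step 3: the limit.} Let $R\to\infty$, and let $\xi\le\xi'$ stay within bounded distance of $R\zeta$. Let $V\in\cT_\xi\cap\cF_{\xi'}$ be nonzero, of rank at most $n\delta$. For $a>0$ and $V^{>a}\ne0$ we have $\xi'(\rk V^{>a})\ge\rho(\deg V^{>a})>0$. The corresponding quotients satisfy the opposite inequality with $\xi$. So $V$ is positive for large $R$. Moreover
\[
\xi(\rk V)<\rho(\deg V)\le\xi'(\rk V),
\]
so $|\rho(\deg V)|\ge\epsilon R-O(1)$. The largest absolute value of a slope of $V$ therefore tends to infinity, and by \eqref{eq:bound} so does $\zeta(\deg V)$, uniformly in $V$.

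Thus $W(\xi',\xi)\to1$. By \eqref{eq:cocycle} the same holds without the condition $\xi\le\xi'$. In particular $g=\lim_{R\to\infty}W(R\zeta,0)$ exists. Passing to the limit in
\[
W(R\zeta+\rho,R\zeta)\,W(R\zeta,0)=W(R\zeta+\rho,\rho)\,W(\rho,0)
\]
gives $g=\tau(g)\mathbf E$. We also have $\lim\Pi_{R\zeta}=g\,\Pi_0\,g^{-1}$.

\emph{Step 4: identification of the limit.} For $R>0$, an $R\zeta$-stable module is positive, by the argument of Step 3. So it suffices to show that, in a bounded family of framed locally free modules, $R\zeta$-stability agrees with generic stability for large $R$.

In such a family, $\rho(\deg)$ is bounded above on submodules and below on quotients, and it is positive on nonzero torsion quotients. So generic stability implies $R\zeta$-stability for large $R$.

Conversely, consider the members that violate generic stability through an unframed submodule with $\rho(\deg)\ge-m$ or an unframed quotient with $\rho(\deg)\le m$. They form an increasing sequence of constructible sets. The union is the constructible set of generically unstable members. Since $\bC$ is uncountable, the sequence stabilizes at some $m$. For $R>m/\epsilon$, none of these members is $R\zeta$-stable.

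Therefore $B_n$ is the coefficient of $\sx^{n\delta+\alpha_\infty}$ in $g\,\sx^{\alpha_\infty}g^{-1}$. Proposition \ref{prop:diff} completes the proof.
\end{proof}

\section{The Nekrasov Conjecture}\label{sec:Nek}

\subsection{The general case}

\begin{theorem}\label{thm:main}
Let $G$ be any simple, simply connected complex group. Let $\theta=0$, or let $\theta=1$ with $G$ of type $C_r$, $r\ge2$. Let $X$ be the threefold of Section \ref{sec:X}. Then each $Z^\theta_n(z;tq,t/q)$ is a rational function, regular along $t=1$, and
\[
\frac{Z^{PT}}{Z^{PT}|_{\Lambda=0}}=\sum_{n\ge0}\big((-1)^\theta t^{h^\vee}\Lambda\big)^nZ_n^\theta(z;tq,t/q),
\]
\[
\frac{Z^{GW}}{Z^{GW}|_{\Lambda=0}}=\sum_{n\ge0}\big((-1)^\theta\Lambda\big)^nZ_n^\theta\big(z;e^{\sqrt{-1}\hbar},e^{-\sqrt{-1}\hbar}\big).
\]
The right hand sides are expanded first in $z^{\alpha_1},\dots,z^{\alpha_r}$, and then in $q$ or $\hbar$.
\end{theorem}

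\begin{proof}
By Theorem \ref{thm:inst} and Proposition \ref{prop:diff},
\[
(-1)^{\theta n}t^{nh^\vee}Z_n^\theta=f/h,
\]
where $h$ is a product of factors $1\pm t^kz^u$ with $u\ne0$, and $f$ is a Laurent polynomial in $z$ and $q$ over $\bQ(t)$. Proposition \ref{prop:BS} and Theorem \ref{thm:B} give
\[
h\cdot PT_n=f\cdot PT_0 .
\]
By the second part of Proposition \ref{prop:BS}, $PT_n$ and $PT_0$ are power series in the $z^{\alpha_i/2}$, $1\le i\le r$, with coefficients in $\bZ[t^{\pm1}]((q))$. The constant term of $PT_0$ is $1$. So $f$ has coefficients in $\bZ[t^{\pm1}]$. This proves the first identity and the regularity along $t=1$.

The spaces of $1$-cycles on $X$ of a given class are compact, by Theorem \ref{thm:X}(c). Pardon's theorem \cite{Par} applies to any smooth Calabi--Yau threefold and any such class $\beta$. It says that $\sum_\chi PT_{\chi,\beta}(1)(-q)^\chi$ is a rational function of $q$, whose value at $q=e^{\sqrt{-1}\hbar}$ is the disconnected Gromov--Witten series in class $\beta$. Setting $t=1$ gives the second identity.
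\end{proof}

\subsection{Special cases}

\begin{example}
For $G=SL_2$, the threefold $X$ is the canonical bundle of $\bP^1\times\bP^1$. The fibre and base classes have weights $Q_F=z^{\alpha_1}$ and $Q_B=\Lambda z^{\alpha_1}$. Thus \eqref{eq:GW} is an expansion in $Q_B/Q_F$, and it is the case $m=0$ of the main theorem of \cite{Zho}.
\end{example}

\begin{example}
In type $C_r$ we have $M_1=\bC^2\times(\bC^{2r}\setminus0)/\pm1$ and $h^\vee=r+1$. In the standard coordinates $z_1,\dots,z_r$ on the torus,
\[
Z_1^\theta=\frac1{2(1-q_1)(1-q_2)}\sum_{\varepsilon=\pm1}\frac{\varepsilon^\theta}{\prod_{j=1}^r(1-\varepsilon tz_j)(1-\varepsilon t/z_j)} .
\]
If $r\equiv\theta\pmod2$, the lowest term in $z$ of the coefficient of $\Lambda$ in \eqref{eq:PT} is
\[
\frac{-q\,z_1\cdots z_r}{(1-tq)(1-q/t)} .
\]
This is the refined contribution of a single rational curve with normal bundle $\cO(-1)\oplus\cO(-1)$.
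\end{example}

\end{document}
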